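\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Eigenvalue Bounds and Weyl's Law\\ For Media With Integrable Compliance}
\author{Claude}
\date{Autonomous unpublished manuscript}
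\maketitle

\begin{abstract}
The vibrations of a medium with stiffness $a$ and density $\rho$ are described by an eigenvalue problem $\A^*(a\A u)=\lam\rho u$, where $\A$ is an elliptic operator of order $\ell$ in $\R^d$.
The scale-invariant bound for the number of eigenvalues in terms of $\|a^{-1}\|_{L^p}\|\rho\|_{L^q}$, with $1/p+1/q=2\ell/d$, follows from Cwikel's theorem if $p,q>1$, and it is false if $q=1<p$.
We settle the remaining endpoint $p=1$.
There the bound holds if and only if $\A$ is {\it canceling}, or weakly canceling when $\ell=d$.
In that case Weyl's law is valid on arbitrary open sets; otherwise the spectrum need not even be discrete.
The results apply to conductors, elastic bodies and plates in two dimensions.
For planar conductors we obtain an explicit constant, allow the resistivity to be any finite measure, and show that its singular part does not raise the Weyl bound.
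\end{abstract}

\section{Introduction}

Elliptic operators with degenerate coefficients describe composites with soft inclusions, damaged elastic bodies, and diffusion across thin barriers.
Their eigenvalue problems typically have the form
\begin{equation}\label{eq:EVP}
 \A^*(a\,\A u)=\lam\rho\,u\qquad\text{in }\Om\subset\R^d ,
\end{equation}
where $\A$ is a differential operator of order $\ell$, such as the gradient, the symmetric gradient or the Hessian.
We call $a$ the stiffness, $a^{-1}$ the compliance and $\rho$ the density.
For smooth media, the number $N(\lam)$ of eigenvalues below $\lam$ grows like $\lam^{d/2\ell}$, with a coefficient given by a volume in phase space.
A basic question is how strongly the medium may degenerate before this law breaks down.

In \cite{BS72,BS80}, Birman and Solomyak proved Weyl's law on bounded domains for measurable coefficients with $a^{-1}\in L^p$, $\rho\in L^q$ and $1/p+1/q<2\ell/d$.
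Tashchiyan \cite{Ta} extended their results for operators that degenerate at the boundary; see \cite{FH} for further references and a recent application.
In the limiting case one expects the scale-invariant estimate
\begin{equation}\label{eq:critical}
 N(\lam)\le C\big(\lam\,\|a^{-1}\|_{L^p}\|\rho\|_{L^q}\big)^{d/2\ell},
 \qquad \frac1p+\frac1q=\frac{2\ell}{d}.
\end{equation}
For $p=\infty$ and $q>1$, this is the Cwikel--Lieb--Rozenblum bound \cite{Cw,Li,Ro}.
More generally, two applications of Cwikel's theorem give \eqref{eq:critical} whenever $p,q>1$.
For $q=1<p$ the estimate is false, because it would imply that functions in $W^{\ell,d/\ell}$ are bounded.
The best known instance is the Laplacian in the plane.
There Solomyak \cite{So} found that $L^1$ should be replaced by $L\log L$; see \cite{Po} for systems and later developments.

The endpoint $p=1$ is of a different nature.
For the lowest eigenvalue, \eqref{eq:critical} then amounts to a Sobolev inequality with $\|\A u\|_{L^1}$ on the right-hand side.
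Following Bourgain and Brezis \cite{BB}, Van Schaftingen \cite{VS} showed that such inequalities are governed by an algebraic property of $\A$, called cancellation.
The case $\ell=d$ was treated by Bousquet and Van Schaftingen \cite{BVS} and completed by Rai\c t\u a \cite{Ra}.
These results concern one function at a time, as does the related theorem of Cohen, DeVore, Petrushev and Xu \cite{CDPX} on adaptive approximation in $BV(\R^2)$.
To our knowledge, the growth of the higher eigenvalues has remained undetermined at $p=1$, even for $-\nabla\cdot(a\nabla)$ in the plane.
For that operator with scalar $a$, the condition $1/a\in L^1$ says precisely that Weyl's coefficient is finite.

Here we resolve the endpoint $p=1$ for all homogeneous elliptic operators $\A$ with constant coefficients.
In Section \ref{sec:problem}, we formulate the eigenvalue problem and the cancellation condition.
In Section \ref{sec:analysis}, we prove that this condition is necessary and sufficient for \eqref{eq:critical} with $p=1$, and that it implies Weyl's law.
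The main point is that cancellation allows us to replace a logarithmic kernel by a bounded one, whose singular values can be estimated for every finite measure.
In Section \ref{sec:planar}, we discuss planar media, including barriers of zero thickness and the Robin problem on rough domains.
Section \ref{sec:conc} contains some closing remarks.

\section{Weighted eigenvalue problem}\label{sec:problem}

We first define the counting function of \eqref{eq:EVP} and then recall the cancellation condition.

\subsection{Counting function}

Let $d\ge2$, let $V$ and $W$ be finite-dimensional complex Hilbert spaces, and set
\[
 \A=A(D),\qquad D=-i\nabla,\qquad A(\xi)=\sum_{|\alpha|=\ell}A_\alpha\xi^\alpha:V\to W .
\]
We always assume that $\A$ is \emph{elliptic}, that is, $A(\xi)$ is injective for $\xi\in\R^d\setminus\{0\}$.
The endpoint $p=1$ occurs in \eqref{eq:critical} exactly when $d/2\le\ell\le d$.
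We assume this from now on, and define
\begin{equation}\label{eq:exponents}
 \frac1q=\frac{2\ell}{d}-1,\qquad r=\frac d\ell\in[1,2],\qquad \sigma=\frac{d}{d-\ell}\in[2,\infty].
\end{equation}
Thus $1/r=1/2+1/(2q)$ and $1/q+2/\sigma=1$.

Let $\Om\subset\R^d$ be any nonempty open set, and let $0\le\rho\in L^q(\Om)$.
The stiffness $a\in L^1_{\rm loc}(\Om)$ takes values in the positive definite operators on $W$.
We denote by
\[
 w(x)=|a(x)^{-1}|
\]
the operator norm of the compliance, so that $a\ge w^{-1}I$.
The functions $w$ and $\rho$ are extended by zero outside $\Om$.
The energy is
\[
 B[u]=\int_\Om (a\,\A u,\A u)_W\,dx,\qquad u\in C_c^\infty(\Om;V).
\]
We define $N(\lam)$ as the supremum of the dimensions of the subspaces of $C_c^\infty(\Om;V)$ on which $B[u]<\lam\int\rho|u|^2$ for all $u\ne0$.
This is the usual variational definition of the number of Dirichlet eigenvalues of \eqref{eq:EVP} below $\lam$.

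\subsection{Cancellation}

For $\xi\neq0$, let
\[
 A^\dagger(\xi)=\big(A(\xi)^*A(\xi)\big)^{-1}A(\xi)^*,\qquad P(\xi)=I-A(\xi)A^\dagger(\xi).
\]
Then $P(\xi)$ is the orthogonal projection onto the complement of $\ran A(\xi)$, and $PA=0$.
Let $M$ and $M^\dagger$ denote the averages of $P$ and $A^\dagger$ over the unit sphere $\Sph$.
Since $(Me,e)_W$ is the average of $|P(\xi)e|^2$, we have $M\ge0$ and
\[
 \ker M=\bigcap_{\xi\ne0}\ran A(\xi).
\]
The operator $\A$ is \emph{canceling} if $\ker M=\{0\}$ \cite{VS}.
When $\ell=d$, it is \emph{weakly canceling} if $\ker M\subset\ker M^\dagger$ \cite{Ra}.
Our condition is
\begin{equation}\tag{C}\label{eq:C}
 \text{$\ell<d$ and $\A$ is canceling,\quad or\quad $\ell=d$ and $\A$ is weakly canceling.}
\end{equation}

\section{Analysis of the endpoint case}\label{sec:analysis}

\subsection{Assumptions and definitions}

We write $\ip{\cdot,\cdot}$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\R^d)$.
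A function also denotes the operator of multiplication by it.

\subsubsection{Singular values}

For a compact operator $T$ with singular values $s_1(T)\ge s_2(T)\ge\cdots$, let $n(s,T)$ be the number of those exceeding $s$.
For $t>0$, set
\[
 \Delta_t(T)=\limsup_{s\to0}s^tn(s,T),\qquad \delta_t(T)=\liminf_{s\to0}s^tn(s,T).
\]
The inequality $n(s+s',S+T)\le n(s,S)+n(s',T)$ gives the standard estimate
\begin{equation}\label{eq:perturb}
 \big|\Delta_t(S)^{\frac1{t+1}}-\Delta_t(T)^{\frac1{t+1}}\big|\le\Delta_t(S-T)^{\frac1{t+1}},
\end{equation}
which remains true with $\delta_t$ on the left-hand side \cite{BS80}.
The functional $\Delta_t$ is subadditive on direct sums, and it vanishes on trace class operators if $t\ge1$.
We also use that $s_{2k-1}(ST)\le s_k(S)s_k(T)$, and that
\begin{equation}\label{eq:HS}
 s_{j+k}(T)\le k^{-1/2}\|T-T'\|_{\rm HS}\qquad\text{if $T'$ has rank at most $j$,}
\end{equation}
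where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.

Let $\cE$ be the completion of $C_c^\infty(\Om;V)$ in the norm $B^{1/2}$.
If the map $J_\rho u=\rho^{1/2}u$ extends to a compact operator from $\cE$ to $L^2$, then
\begin{equation}\label{eq:Nn}
 N(\lam)=n(\lam^{-1/2},J_\rho).
\end{equation}

\subsubsection{Kernels of degree zero}

We call a matrix-valued function $K$ on $\R^d$ \emph{admissible} if it is bounded, smooth away from the origin, and satisfies
\begin{equation}\label{eq:admissible}
 |\partial^\alpha K(x)|\le C|x|^{-|\alpha|},\qquad x\ne0,\quad|\alpha|\le d .
\end{equation}
The letter $K$ also denotes convolution with $K$.

Suppose that $\kappa$ is smooth away from the origin, homogeneous of degree $-d$, and has mean zero on $\Sph$.
Then its principal value is a homogeneous distribution of degree $-d$.
Hence the multiplier $\kappa(D)$ is convolution with a function $K$ that is homogeneous of degree zero and smooth away from the origin \cite[Theorems 7.1.16 and 7.1.18]{Ho}.
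With $K(0)=0$, this kernel is admissible.

For $\vartheta\in C_c^\infty(\R^d)$, the kernel $\vartheta(D)K$ of the multiplier $\vartheta\kappa$ is smooth and admissible as well.
Indeed, $K$ is the sum of a compactly supported function and a smooth function whose derivatives of order $j$ are $O((1+|x|)^{-j})$.
Convolution with a Schwartz function turns the first part into a Schwartz function and preserves the bounds on the second.

\subsubsection{Two classical results}

Cwikel's theorem \cite{Cw} implies that, for $0<\tau<d/2$,
\begin{equation}\label{eq:Cwikel}
 s_k\big(\psi|D|^{-\tau}\big)\le Ck^{-\tau/d}\|\psi\|_{L^{d/\tau}} .
\end{equation}
Next, let $b$ be a smooth matrix symbol that is homogeneous of degree $-\gamma<0$ for $|\xi|\ge1$, and let $t=d/\gamma$.
For $\phi,\psi\in C_c^\infty(\R^d)$, the asymptotic formula of Birman and Solomyak \cite{BS77} reads
\begin{equation}\label{eq:BS}
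 \Delta_t\big(\phi\,b(D)\psi\big)=\frac1{d(2\pi)^d}\int_{\R^d}|\phi\psi|^t\,dx\int_{\Sph}\tr\,(bb^*)^{t/2}\,d\xi .
\end{equation}
Recall also that the kernel of $b(D)$ agrees with a Schwartz function outside any neighborhood of the origin.

\subsection{Statement of main results and discussion}

The main results are Theorem \ref{thm:bound}, on the eigenvalue bound, and Theorem \ref{thm:Weyl}, on Weyl's law.
We derive them here from a short proposition and four lemmas; the lemmas are proved in Section \ref{sec:proofs}.

\begin{lemma}\label{lem:kernel}
Let $K$ be admissible, and let $\mu,\nu$ be finite Borel measures on $\R^d$.
The integral operator $K_{\nu,\mu}:L^2(\mu)\to L^2(\nu)$ with kernel $K(x-y)$ satisfies
\[
 s_k(K_{\nu,\mu})\le \frac Ck\,\mu(\R^d)^{1/2}\nu(\R^d)^{1/2},\qquad k\ge1,
\]
where $C$ depends only on $K$.
In particular,
\begin{equation}\label{eq:kernel}
 s_k(\psi_1K\psi_2)\le Ck^{-1}\|\psi_1\|\,\|\psi_2\|,\qquad\psi_1,\psi_2\in L^2(\R^d).
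\end{equation}
\end{lemma}

For homogeneous $K$, this is the rank-one case of a weak type $(1,1)$ estimate for a Schur multiplier.
Estimates of that kind go back to Nazarov and Peller \cite{NP}, and were obtained in \cite{CPSZ,CSZ} from noncommutative Calder\'on--Zygmund theory.
We give an elementary proof by piecewise polynomial approximation, in the spirit of \cite{BS80}.

The next result produces the admissible kernels that we need.
The removal of a logarithmic singularity by means of the constraint satisfied by $\A u$ is known from the theory of $L^1$ estimates \cite{Ma,BVS,Ra}.

\begin{proposition}\label{prop:rep}
Suppose \eqref{eq:C} holds.
Then there is an admissible kernel $K$ such that, for all $u\in C_c^\infty(\R^d;V)$,
\begin{align}
 \big\||D|^{\ell-d/2}u\big\|^2&\le C\ip{K\A u,\A u} &&\text{if }\ell<d,\label{eq:rep1}\\
 u&=K\A u &&\text{if }\ell=d.\label{eq:rep2}
\end{align}
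\end{proposition}

\begin{proof}
For $\ell<d$, let $K$ be the kernel of the mean-zero multiplier
\begin{equation}\label{eq:kappa}
 \kappa(\xi)=|\xi|^{-d}\big(M-P(\xi)\big).
\end{equation}
As $PA=0$ and $M$ is positive definite, $A^*\kappa A=|\xi|^{-d}A^*MA\ge c|\xi|^{2\ell-d}I$.
This gives \eqref{eq:rep1}.
For $\ell=d$, the inclusion $\ker M\subset\ker M^\dagger$ yields a linear map $Z$ with $M^\dagger=ZM$.
Then $\kappa=A^\dagger-|\xi|^{-d}ZP$ has mean zero and satisfies $\kappa A=I$, which gives \eqref{eq:rep2}.
\end{proof}

For the converse we need the following known fact \cite{VS,Ra}, whose short proof we include.

\begin{lemma}\label{lem:failure}
If \eqref{eq:C} fails, then for every ball $U$ the ratio $\|u\|_{L^\sigma}/\|\A u\|_{L^1}$ is unbounded on $C_c^\infty(U;V)\setminus\{0\}$.
\end{lemma}

Together, these results characterize the endpoint estimate.

\begin{theorem}\label{thm:bound}
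Let $\A$ be elliptic of order $\ell\in[d/2,d]$, and let $q$ be given by \eqref{eq:exponents}.
\begin{enumerate}
\item If \eqref{eq:C} holds, then there is a constant $C$, depending only on $\A$, such that for all $\Om$, $a$, $\rho$ with $a^{-1}\in L^1(\Om)$ and all $\lam>0$,
\begin{equation}\label{eq:main}
 N(\lam)\le C\big(\lam\,\|a^{-1}\|_{L^1(\Om)}\|\rho\|_{L^q(\Om)}\big)^{d/2\ell}.
\end{equation}
\item If \eqref{eq:C} fails, then on every $\Om$ there are a locally bounded scalar $a$ with $a^{-1}\in L^1(\Om)$ and a density $\rho\in L^q(\Om)$ such that $N(\lam)=\infty$ for all $\lam>0$.
If $\ell=d/2$, one may take $\rho=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
1.\ By \eqref{eq:Nn}, it suffices to show that
\begin{equation}\label{eq:sk}
 s_k(J_\rho)\le Ck^{-1/r}\|w\|_{L^1}^{1/2}\|\rho^{1/2}\|_{L^{2q}} .
\end{equation}
The map $Gu=w^{-1/2}\A u$ is a contraction from $\cE$ to $L^2$.
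If $\ell=d$, then $J_\rho=(\rho^{1/2}Kw^{1/2})G$ by \eqref{eq:rep2}, and \eqref{eq:sk} follows from \eqref{eq:kernel}.

If $\ell<d$, set $\tau=\ell-d/2$ and $Ru=|D|^\tau u$.
By \eqref{eq:rep1},
\[
 \|Ru\|^2\le C\ip{w^{1/2}Kw^{1/2}Gu,Gu}.
\]
The min-max principle and \eqref{eq:kernel} give $s_k(R)\le Ck^{-1/2}\|w\|_{L^1}^{1/2}$.
Now $J_\rho=\rho^{1/2}|D|^{-\tau}R$.
For $\tau=0$, this proves \eqref{eq:sk}.
For $\tau>0$, we have $d/\tau=2q$, and \eqref{eq:sk} follows from \eqref{eq:Cwikel} and the product inequality for singular values.

2.\ Choose disjoint balls $U_j\subset\Om$, $j\ge1$.
Lemma \ref{lem:failure} provides $u_j\in C_c^\infty(U_j;V)$ with $\|\A u_j\|_{L^1}=2^{-j}$ and $\|u_j\|_{L^\sigma}\ge2^j$.
By duality, there are $\rho_j\ge0$ supported in $U_j$ with $\|\rho_j\|_{L^q}\le2^{-j}$ and $\int\rho_j|u_j|^2\ge1$.
Set
\begin{equation}\label{eq:adapted}
 a=\Big(e^{-|x|}+\sum_j|\A u_j|\Big)^{-1},\qquad\rho=\sum_j\rho_j .
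\end{equation}
Then $a^{-1}\in L^1$ and $B[u_j]\le\|\A u_j\|_{L^1}=2^{-j}$.
Since the supports are disjoint, $B[u]\le2^{-k}\int\rho|u|^2$ on the span of $\{u_j:j\ge k\}$.
Hence $N(\lam)=\infty$ for every $\lam>0$.
If $q=\infty$, then $\rho\le1$, and replacing $\rho$ by $1$ cannot decrease $N$.
\end{proof}

A weight that is reciprocal to a gradient, as in \eqref{eq:adapted}, converts a bound in $L^1$ into a bound on Rayleigh quotients.
Baffet, Grote and Tang \cite[Lemma 4]{BGT} used this device to bound the low eigenvalues associated with a piecewise constant medium.
The same device turns \eqref{eq:main} into a Sobolev inequality for orthonormal families.

\begin{corollary}\label{cor:ON}
Let $\ell=d/2$, and let $\A$ be canceling.
There is a constant $c>0$ such that all $L^2$-orthonormal $u_1,\dots,u_k\in C_c^\infty(\R^d;V)$ satisfy
\begin{equation}\label{eq:ON}
 \int_{\R^d}\Big(\sum_{j=1}^k|\A u_j|^2\Big)^{1/2}dx\ge c\,k .
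\end{equation}
\end{corollary}

\begin{proof}
Take $\rho=1$ and $a^{-1}=w=(\sum_j|\A u_j|^2)^{1/2}+\eps e^{-|x|}$.
On the span of the $u_j$, the form $B$ has trace at most $\|w\|_{L^1}$.
By \eqref{eq:main}, its $j$-th eigenvalue is at least $j/(C\|w\|_{L^1})$.
We sum over $j$ and let $\eps\to0$.
\end{proof}

Applying the Sobolev inequality to each $u_j$ and using Minkowski's inequality gives only $c\sqrt k$ in \eqref{eq:ON}.
Disjoint translates of one function show that the order $k$ is optimal.

We now turn to asymptotics.
For a positive definite operator $a_0$ on $W$, define
\[
 \Theta(a_0)=\frac1{d(2\pi)^d}\int_{\Sph}\tr\big(A(\xi)^*a_0A(\xi)\big)^{-r/2}\,d\xi .
\]
The function $\Theta$ is continuous and homogeneous of degree $-r/2$, and $\Theta(a)\le Cw^{r/2}$.

\begin{lemma}\label{lem:lower}
If $\rho$ is continuous on $\Om$, then
\[
 \liminf_{\lam\to\infty}\lam^{-r/2}N(\lam)\ge\int_\Om\rho^{r/2}\Theta(a)\,dx .
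\]
Neither \eqref{eq:C} nor the integrability of $w$ is required.
\end{lemma}

\begin{lemma}\label{lem:upper}
Suppose \eqref{eq:C} holds and $w\in L^1(\Om)$.
Let $\rho=\zeta^2$ on $\Om$, where $\zeta\equiv1$ if $\ell=d/2$, and $0\le\zeta\in C_c^\infty(\Om)$ if $\ell>d/2$.
Then
\[
 \Delta_r(J_\rho)\le\int_\Om\zeta^r\Theta(a)\,dx .
\]
\end{lemma}

\begin{theorem}\label{thm:Weyl}
Let $\A$ be elliptic of order $\ell\in[d/2,d]$ and satisfy \eqref{eq:C}.
Let $\Om$ be any open set, $a\in L^1_{\rm loc}(\Om)$ and $a^{-1}\in L^1(\Om)$.
Suppose that $\rho=1$ if $\ell=d/2$, and that $0\le\rho\in L^q(\Om)$ otherwise.
Then
\begin{equation}\label{eq:Weyl}
 \lim_{\lam\to\infty}\lam^{-d/2\ell}N(\lam)=\int_\Om\rho^{d/2\ell}\,\Theta(a)\,dx<\infty .
\end{equation}
\end{theorem}

\begin{proof}
For $\ell=d/2$, combine Lemmas \ref{lem:lower} and \ref{lem:upper} with \eqref{eq:Nn}.
For $\ell>d/2$, the same lemmas give \eqref{eq:Weyl} when $\rho^{1/2}\in C_c^\infty(\Om)$.
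By \eqref{eq:sk} and \eqref{eq:perturb}, both $\Delta_r(J_\rho)$ and $\delta_r(J_\rho)$ depend continuously on $\rho^{1/2}\in L^{2q}$.
So does the integral in \eqref{eq:Weyl}, by H\"older's inequality.
Since $q<\infty$, the result follows by density.
\end{proof}

\begin{remark}\label{rem:iff}
Let $\ell=d/2$ and $\rho=1$, let $\A$ be canceling, and let $a$ be scalar.
Then $\Theta(a)$ is a constant multiple of $1/a$.
By Lemma \ref{lem:lower} and Theorem \ref{thm:Weyl}, we have $N(\lam)=O(\lam)$ \emph{if and only if} $1/a\in L^1(\Om)$.
Moreover, $\sup_\lam N(\lam)/\lam$ is comparable to $\int_\Om a^{-1}$, with constants that depend only on $\A$.
\end{remark}

\subsection{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
We may treat each entry of $K$ separately, and assume by homogeneity that $\mu$ and $\nu$ are probability measures.
Let $\bar\mu=(\mu+\nu)/2$.
The operator $K_{\nu,\mu}$ has the same singular values as
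\[
 (d\nu/d\bar\mu)^{1/2}\,K_{\bar\mu,\bar\mu}\,(d\mu/d\bar\mu)^{1/2},
\]
and both densities are at most $2$.
Thus we may assume that $\mu=\nu$.

Fix $k\ge1$ and set $X_1=\R^d$.
As long as $\mu(X_j)>1/k$, choose a closed ball of smallest radius $r_j\ge0$ among those that meet $X_j$ in a set of measure at least $1/k$.
Such a ball exists: the centers of a minimizing sequence stay bounded because $\mu$ is finite, and any limiting closed ball has the required measure.
Let $c_j$ be its center, let $E_j$ be its intersection with $X_j$, and set $X_{j+1}=X_j\setminus E_j$.
The process stops after $m\le k$ steps, with $\mu(X_{m+1})\le1/k$.
The sets
\[
 X_j\times E_j,\qquad E_j\times X_{j+1}\qquad(1\le j\le m),\qquad X_{m+1}\times X_{m+1}
\]
form a partition of $\R^d\times\R^d$.
We approximate the kernel on each of them.

Consider $(x,y)\in X_j\times E_j$.
If $r_j=0$, then $E_j$ is a single point, and the kernel has rank at most one on this set.
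Suppose $r_j>0$.
By minimality, each ball of radius $r_j/2$ meets $X_j$ in a set of measure less than $1/k$.
Covering by such balls, we get
\begin{equation}\label{eq:growth}
 \mu\{x\in X_j:|x-c_j|\le2^ir_j\}\le C2^{id}/k,\qquad i\ge0 .
\end{equation}
For $|x-c_j|>2r_j$, let $T_j(x,\cdot)$ be the Taylor polynomial of degree $d-1$ of $y\mapsto K(x-y)$ at $c_j$.
For all other $x$, set $T_j(x,\cdot)=0$.
The rank of the kernel $T_j$ is bounded in terms of $d$, and \eqref{eq:admissible} gives
\[
 |K(x-y)-T_j(x,y)|\le C\min\{1,\,r_j/|x-c_j|\}^{d}.
\]
Summing over dyadic shells and using \eqref{eq:growth}, we obtain
\[
 \int_{E_j}\int_{X_j}|K(x-y)-T_j(x,y)|^2\,d\mu(x)\,d\mu(y)
 \le C\mu(E_j)\sum_{i\ge0}2^{-2id}\,\frac{2^{id}}k\le\frac{C\mu(E_j)}k .
\]

The sets $E_j\times X_{j+1}$ are treated in the same way, with $x$ and $y$ exchanged.
On $X_{m+1}\times X_{m+1}$ we approximate by zero, with squared error at most $C/k^2$.
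Since $\sum_j\mu(E_j)\le1$, we have found an operator $T$ of rank at most $C_0k$, for an integer $C_0=C_0(d)$, such that $\|K_{\mu,\mu}-T\|_{\rm HS}^2\le C/k$.
By \eqref{eq:HS}, $s_{(C_0+1)k}(K_{\mu,\mu})\le C/k$.
As $s_1(K_{\mu,\mu})\le\sup|K|$, the first assertion follows.
For \eqref{eq:kernel}, take $d\nu=|\psi_1|^2dx$ and $d\mu=|\psi_2|^2dx$.
\end{proof}

For the remaining proofs, fix a radial function $\varphi\in C_c^\infty(\{|\xi|<1\})$ with $0\le\varphi\le1$ and $\varphi=1$ near the origin, and set $\chi=1-\varphi$.

\begin{proof}[Proof of Lemma \ref{lem:failure}]
Choose $0\ne e\in\ker M$, with $M^\dagger e\ne0$ if $\ell=d$.
For $R>1$, define the Schwartz function $u_R$ by
\[
 \hat u_R(\xi)=\big(\varphi(\xi/R)-\varphi(\xi)\big)A^\dagger(\xi)e .
\]
Since $AA^\dagger e=e$, the norms $\|\A u_R\|_{L^1}$ are bounded independently of $R$.
If $\ell=d$, then $u_R(0)=c\,(\log R)M^\dagger e$ with $c\ne0$, so $\|u_R\|_{L^\infty}\to\infty$.

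If $\ell<d$, then $u_R$ converges in the sense of distributions to $v-\varphi(D)v$, where $\hat v=A^\dagger e$.
The function $v$ is nonzero, smooth away from the origin, and homogeneous of degree $\ell-d=-d/\sigma$.
Thus it does not belong to $L^\sigma$ near the origin, whereas $\varphi(D)v$ is bounded.
Again $\|u_R\|_{L^\sigma}\to\infty$.

Finally, we truncate $u_R$ and use that the ratio is invariant under translations and dilations.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
First let $\rho=1$.
Consider a cube $Q\subset\subset\Om$ and a constant positive definite $a_0$ such that $\int_Q|a-a_0|\le\eps^2|Q|$, with $\eps$ small.
Below, $C$ depends only on $a_0$ and $\A$.
Choose $\eta\in C_c^\infty(Q)$ with $0\le\eta\le1$ and $\int_Q(1-\eta^2)\le\eps^2|Q|$.

Let $L\subset L^2(Q;V)$ be spanned by the orthonormal functions $|Q|^{-1/2}e^{i\xi\cdot x}z$.
Here $\xi\ne0$ runs over the frequencies that are periodic on $Q$, and $z$ runs over orthonormal eigenvectors of $A(\xi)^*a_0A(\xi)$ with eigenvalue below $\lam$.
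Counting lattice points gives
\[
 \dim L=(1+o(1))\,\Theta(a_0)|Q|\lam^{r/2},\qquad\lam\to\infty .
\]
Each basis function $v$ satisfies the pointwise bounds $|\A v|^2\le C\lam/|Q|$ and $|[\A,\eta]v|^2=O(\lam^{1-1/\ell})$.
Hence, for large $\lam$, the nonnegative form
\[
 S[v]=\int_Q(1-\eta^2)|v|^2+\frac1\lam\int_Q\Big(|a-a_0|\,|\A v|^2+|a|\,|[\A,\eta]v|^2\Big)
\]
has trace at most $C\eps^2\dim L$ on $L$.
So there is a subspace of dimension at least $(1-C\eps)\dim L$ on whose unit sphere $S\le\eps$.
For $v$ in that sphere,
\[
 \|\eta v\|^2\ge1-\eps,\qquad B[\eta v]^{1/2}\le\big((1+\eps)\lam\big)^{1/2}+(\eps\lam)^{1/2}.
\]
The counting function $N_Q$ of the cube therefore satisfies
\begin{equation}\label{eq:cube}
 \liminf_{\lam\to\infty}\lam^{-r/2}N_Q(\lam)\ge(1-C\sqrt\eps)\,\Theta(a_0)|Q| .
\end{equation}

Now let $\rho$ be continuous, let $0<\theta<1$, and set $F=\min\{\rho^{r/2}\Theta(a),1/\theta\}$.
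Let $x$ be a Lebesgue point of $a$ and $F$ with $F(x)>0$.
By \eqref{eq:cube} with $a_0=a(x)$ and the continuity of $\rho$, all sufficiently small cubes $Q$ centered at $x$ satisfy
\[
 \liminf_{\lam\to\infty}\lam^{-r/2}N_Q(\lam)\ge(1-\theta)\int_QF .
\]
By Vitali's theorem, countably many disjoint cubes of this kind cover almost all of $\{F>0\}$.
Since $N\ge\sum_QN_Q$, we conclude by Fatou's lemma and by letting $\theta\to0$.
\end{proof}

For the upper bound, we need to allow one rough weight in \eqref{eq:BS}.
This is a standard consequence of the methods of \cite{BS80}.

\begin{lemma}\label{lem:rough}
If $\gamma>d/2$, then \eqref{eq:BS} holds for all $\phi\in C_c^\infty(\R^d)$ and $\psi\in L^2(\R^d)$.
\end{lemma}

\begin{proof}
Let $T=\phi\,b(D)\psi$.
Since $t<2$, the right-hand side of \eqref{eq:BS} is continuous in $\psi\in L^2$.
By \eqref{eq:perturb}, it is thus enough to prove that $s_k(T)\le C_{\phi,b}\,k^{-\gamma/d}\|\psi\|$, and we may take $b$ scalar for this purpose.
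Let $(e_n)_{n\in\mathbb Z^d}$ be the Fourier basis of a cube containing $\supp\phi$.
The Fourier transform of $b(D)^*(\bar\phi e_n)$ has $L^1$ norm at most $C(1+|n|)^{-\gamma}$.
Hence $\|T^*e_n\|\le C(1+|n|)^{-\gamma}\|\psi\|$.
Keeping only the indices with $|n|<R$, we approximate $T$ by an operator of rank $O(R^d)$, with Hilbert--Schmidt error at most $C(1+R)^{d/2-\gamma}\|\psi\|$.
The claim now follows from \eqref{eq:HS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
We split $\A u$ into a regular part and a part with a small weight, and show that the second part is negligible.

\emph{Step 1: finitely many anisotropies.}
The function $H=a^{-1}/w$ takes values in the compact set $\{0\le H\le I\}$.
Given $0<\theta<1$, partition $\Om$ into finitely many measurable sets $X_j$ on which $|H-H_j|\le\theta$, with constant $0\le H_j\le I$.
Set $a_j=(H_j+\theta I)^{-1}$, and let $a'=a_j/w$ on $X_j$.
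Then
\[
 a^{-1}\le(a')^{-1}\le a^{-1}+2\theta wI .
\]
By dominated convergence, $\int\zeta^r\Theta(a')\to\int\zeta^r\Theta(a)$ as $\theta\to0$.
It is therefore enough to show that $\Delta_r(J_\rho)\le\int\zeta^r\Theta(a')$ for fixed $\theta$.

\emph{Step 2: decomposition.}
For $u\in C_c^\infty(\Om;V)$, set
\[
 f=\A u,\qquad\psi_j=\one_{X_j}w^{1/2},\qquad g_j=\one_{X_j}w^{-1/2}a_j^{1/2}f .
\]
Then $f=\sum_j\psi_ja_j^{-1/2}g_j$, and $\sum_j\|g_j\|^2\le B[u]$ because $a'\le a$.
Given $0<\eps<1$, choose real $\phi_j\in C_c^\infty(\R^d)$ with disjoint supports such that
\[
 \psi=\sum_j|\psi_j-\phi_j|\qquad\text{satisfies}\qquad\|\psi\|\le\eps .
\]
To do so, restrict $\psi_j$ to a compact subset of $X_j$ and mollify.
Write
\[
 f=f_1+f_2,\qquad f_1=\sum_j\phi_ja_j^{-1/2}g_j,\qquad f_2=\psi h .
\]
Here $f_1,f_2\in L^2$, and $h$ depends linearly on $u$, with $\|h\|^2\le CB[u]$.
From now on, $C$ may depend on $\theta$, $w$ and $\zeta$, but not on $\eps$.

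The symbols $b_j=\chi\,(A^*a_jA)^{-1}A^*a_j$ satisfy $b_j(D)f=\chi(D)u$ for every $j$.
Choose a measurable partition $(Y_j)$ of $\R^d$ such that $Y_j$ contains a neighborhood of $\supp\phi_j$.
Then
\begin{equation}\label{eq:split}
 J_\rho u=\zeta\varphi(D)u+\sum_j\one_{Y_j}\zeta\,b_j(D)f_1+\sum_j\one_{Y_j}\zeta\,b_j(D)f_2 .
\end{equation}
We denote the three terms by $T_0u$, $T_1u$ and $T_2u$, and regard each $T_i$ as an operator on $\cE$.

\emph{Step 3: the main term.}
For $i\ne j$, the operator $\one_{Y_j}b_j(D)\phi_i$ is the product of $\one_{Y_j}$ and an operator with a Schwartz kernel, so it is of trace class.
The terms of $T_1$ with $i=j$ form a direct sum, composed with the contraction $u\mapsto(g_j)_j$.
Moreover, $b_ja_j^{-1}b_j^*=(A^*a_jA)^{-1}$ on $\Sph$.
Thus \eqref{eq:BS} gives
\[
 \Delta_r(T_1)\le\sum_j\Theta(a_j)\int|\zeta\phi_j|^r\,dx .
\]
When $\zeta\equiv1$, we apply \eqref{eq:BS} after replacing $\zeta$ by a cutoff equal to one near $\supp\phi_j$; the error is again of trace class.
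As $\eps\to0$, the right-hand side tends to $\int\zeta^r\Theta(a')$.
By \eqref{eq:perturb}, it remains to show that
\begin{equation}\label{eq:remainders}
 \Delta_r(T_0)=0,\qquad\Delta_r(T_2)\le C\eps .
\end{equation}

\emph{Step 4: the remainders for $\ell>d/2$.}
Estimate \eqref{eq:sk} with $k=1$ holds for every density in $L^q$, and so $\|u\|_{L^\sigma}^2\le CB[u]$.
Hence $T_0$ maps $\cE$ boundedly into every Sobolev space $H^m$, and the functions in its range are supported in $\supp\zeta$.
It follows that $T_0$ is of trace class.
Lemma \ref{lem:rough} with $\gamma=\ell$ gives $\Delta_r(T_2)\le C\int(\zeta\psi)^r\le C\eps$.

\emph{Step 5: the remainders for $\ell=d/2$.}
Now $r=2$ and $\zeta\equiv1$.
Let $\kappa$ be given by \eqref{eq:kappa}, and let $K_0$ and $K_1$ be the kernels of $\varphi^2\kappa$ and $\chi^2\kappa$.
Both are admissible, since $1-\chi^2\in C_c^\infty$, and $K_0$ is smooth.
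As in Proposition \ref{prop:rep},
\[
 \|T_0u\|^2\le C\ip{K_0f,f}=C\ip{w^{1/2}K_0w^{1/2}Gu,Gu},
\]
where $Gu=w^{-1/2}f$.
For $\phi\in C_c^\infty$, the operator $\phi K_0\phi$ is of trace class.
Letting $\phi\to w^{1/2}$ in $L^2$ and using \eqref{eq:kernel}, we find that $\Delta_1(w^{1/2}K_0w^{1/2})=0$.
Hence $\Delta_2(T_0)=0$.

To estimate $T_2$, set $F_i=\chi(D)|D|^{-d/2}f_i$, so that $\|T_2u\|\le C\|F_2\|$.
Although $f_2$ need not lie in the range of $\A$, the sum $f_1+f_2$ does.
Thus $P(D)F_2=-P(D)F_1$.
Since $M$ is positive definite, we obtain
\begin{align*}
 c\|F_2\|^2&\le\ip{(M-P(D))F_2,F_2}-\ip{P(D)F_2,F_1}\\
 &=\ip{\psi K_1\psi h,h}-\sum_j\ip{\phi_j\,b(D)\psi h,\,a_j^{-1/2}g_j},
\end{align*}
where $b=\chi^2|\xi|^{-d}P$.
By \eqref{eq:kernel} and by Lemma \ref{lem:rough} with $\gamma=d$,
\[
 \Delta_1(\psi K_1\psi)\le C\eps^2,\qquad\Delta_1(\phi_jb(D)\psi)\le C\int|\phi_j|\psi\,dx\le C\eps .
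\]
The maps $u\mapsto h$ and $u\mapsto g_j$ are bounded uniformly in $\eps$.
Taking real parts, we see that $\|T_2u\|^2$ is bounded by the quadratic form of a self-adjoint operator $S$ on $\cE$ with $\Delta_1(S)\le C\eps$.
The min-max principle gives $\Delta_2(T_2)\le C\eps$, which proves \eqref{eq:remainders}.
\end{proof}

\section{Planar examples}\label{sec:planar}

We now consider two classes of media with $d=2$.
The first shows the role of cancellation in elasticity.
The second consists of conductors whose resistivity may concentrate on sets of zero area.

\subsection{Elastic bodies and plates}

The symmetric gradient $e(u)$ is elliptic and canceling.
Indeed, a symmetric matrix in the range of its symbol for every $\xi$ has a quadratic form that vanishes on every vector $\xi^\perp$.
Consider the energy
\[
 \int_\Om\Big(2G\,|e(u)-\tfrac12(\nabla\cdot u)I|^2+\Lambda\,|\nabla\cdot u|^2\Big)dx ,
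\]
with positive shear and bulk moduli $G,\Lambda\in L^1_{\rm loc}(\Om)$, and let $\rho=1$.
If $1/G$ and $1/\Lambda$ are integrable, then Theorem \ref{thm:Weyl} gives
\[
 N(\lam)\sim\frac\lam{4\pi}\int_\Om\Big(\frac1G+\frac1{G+\Lambda}\Big)dx .
\]
The integral is finite as soon as $1/G\in L^1$, but this weaker condition is not sufficient.
The trace-free symmetric gradient has an invertible symbol in the plane, so it is not canceling.
Apply the construction \eqref{eq:adapted} to this operator, set $2G=a$, and choose $\Lambda>0$ so small on $U_j$ that $\int\Lambda|\nabla\cdot u_j|^2\le2^{-j}$.
Then $N(\lam)=\infty$ for all $\lam>0$.

For a plate with energy $\int a|\nabla^2u|^2$ and scalar $a$, we have $\ell=d=2$, and the Hessian is canceling.
Hence
\[
 N(\lam)\sim\frac{\sqrt\lam}{4\pi}\int_\Om\sqrt{\rho/a}\;dx\qquad\text{whenever }\ 1/a,\ \rho\in L^1(\Om).
\]
The energy $\int a|\Delta u|^2$ leads to the same principal symbol.
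However, the Laplacian violates \eqref{eq:C}, and by Theorem \ref{thm:bound} the corresponding statement is false.

\subsection{Conductors with thin barriers}

Let $\mu$ be a finite Borel measure on $\R^2$, with absolutely continuous part $\mu_{\rm ac}$ and singular part $\mu_{\rm s}$.
Let $\cV_\mu$ be the space of real $u\in L^2(\R^2)$ whose distributional gradient has the form $\nabla u=g\mu$ with $g\in L^2(\mu;\R^2)$, and set
\[
 B_\mu[u]=\int|g|^2\,d\mu .
\]
This form is closed.
We denote by $N_\mu$ its counting function relative to the norm of $L^2(\R^2)$.
For $d\mu=\one_\Om a^{-1}dx$, the form extends $\int_\Om a|\nabla u|^2$ from $C_c^\infty(\Om)$.
Adding a multiple of length on a curve creates a barrier across which $u$ may jump.

\begin{theorem}\label{thm:measure}
For every finite measure $\mu$ on $\R^2$ and every $\lam>0$,
\begin{equation}\label{eq:measure1}
 N_\mu(\lam)\le\tfrac12\,\mu(\R^2)\,\lam .
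\end{equation}
Moreover,
\begin{equation}\label{eq:measure2}
 \limsup_{\lam\to\infty}\frac{N_\mu(\lam)}\lam\le\frac{\mu_{\rm ac}(\R^2)}{4\pi}.
\end{equation}
If $d\mu_{\rm ac}=\one_\Om a^{-1}dx$ with $\Om$ open and $a\in L^1_{\rm loc}(\Om)$, then $N_\mu(\lam)/\lam$ converges to the right-hand side of \eqref{eq:measure2}.
\end{theorem}

\begin{proof}
The last assertion follows from \eqref{eq:measure2} and Lemma \ref{lem:lower}.

\emph{Step 1: proof of \eqref{eq:measure1}.}
We adapt the heat kernel argument of Li and Yau \cite{LY}.
Let $u_1,\dots,u_k\in C_c^\infty(U)$ be orthonormal, where $U$ is a disc.
Set
\[
 w=\Big(\sum_j|\nabla u_j|^2+\eps^2\Big)^{1/2},\qquad m=\int_Uw\,dx .
\]
Let $p_t(x,y)$ be the Dirichlet heat kernel of the smooth operator $-\nabla\cdot(w^{-1}\nabla)$ on $U$, and let $Z(t)$ be its trace.
The function $f=p_t(x,\cdot)\ge0$ satisfies $\int f\le1$.
Applying the Sobolev inequality $4\pi\|v\|^2\le\|\nabla v\|_{L^1}^2$ to $v=f^{3/2}$, we get
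\[
 \Big(\int f^2\Big)^2\le\int f^3\le\frac9{16\pi}\Big(\int f^{1/2}|\nabla f|\Big)^2\le\frac9{16\pi}\int wf\int\frac{|\nabla f|^2}w .
\]
We take square roots, integrate in $x$, and use the Cauchy--Schwarz inequality together with $\int p_t(x,y)\,dx\le1$.
The result is $Z(2t)^2\le-\frac{9m}{16\pi}Z'(2t)$, and therefore $Z(t)\le9m/(16\pi t)$.

On the other hand, $\sum_j\int w^{-1}|\nabla u_j|^2\le m$, so Jensen's inequality gives $Z(t)\ge ke^{-tm/k}$.
With $t=k/m$, we obtain $m^2\ge\frac{16\pi}{9e}k^2\ge2k^2$.
Letting $\eps\to0$ proves \eqref{eq:ON} for the gradient, with $c=\sqrt2$.

Now let $u_1,\dots,u_k\in\cV_\mu$ be orthonormal.
We mollify them and multiply by a cutoff $\eta(x/R)$, where $\eta\in C_c^\infty$ equals one on the unit disc.
Mollification does not increase the total variation of the vector $(u_1,\dots,u_k)$.
The error due to the cutoff tends to zero as $R\to\infty$, since the $L^2$ norm of its gradient is independent of $R$.
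The Gram matrices of the approximations tend to the identity.
Hence
\[
 2k^2\le\bigg(\int\Big(\sum_j|g_j|^2\Big)^{1/2}d\mu\bigg)^2\le\mu(\R^2)\sum_jB_\mu[u_j],
\]
which implies \eqref{eq:measure1}.

\emph{Step 2: a small singular part.}
The multiplier $|\xi|^{-4}(2\xi\xi^T-|\xi|^2I)$ has mean zero.
Its kernel $K$ is the one underlying H\'elein's proof of the isoperimetric inequality \cite{He}.
It is even, has mean zero on circles, and takes values in the real symmetric trace-free matrices.
For $u\in C_c^\infty$, Plancherel's theorem gives $\|u\|^2=\ip{K\nabla u,\nabla u}$.
The approximation of Step 1, with a radial mollifier, and dominated convergence extend this to
\[
 \|u\|^2=\ip{K_{\mu,\mu}g,g}_{L^2(\mu)},\qquad u\in\cV_\mu .
\]
The self-adjoint operator $K_{\mu,\mu}$ anticommutes with the rotation of vectors by $\pi/2$, so its spectrum is symmetric.
Thus $N_\mu(\lam)\le\frac12n(1/\lam,K_{\mu,\mu})$.

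Decompose $L^2(\mu)=L^2(\mu_{\rm ac})\oplus L^2(\mu_{\rm s})$.
For real $\phi\in C_c^\infty$, formula \eqref{eq:BS} gives $\Delta_1(\phi K\phi)=\|\phi\|^2/2\pi$, since the low frequencies contribute a trace class operator.
By \eqref{eq:kernel}, this identity extends to $\phi\in L^2$, and so it applies to the first diagonal block of $K_{\mu,\mu}$.
We estimate the other three blocks by Lemma \ref{lem:kernel} and obtain from \eqref{eq:perturb}
\begin{equation}\label{eq:smallsing}
 \Big(\limsup_{\lam\to\infty}\frac{N_\mu(\lam)}\lam\Big)^{1/2}\le\Big(\frac{\mu_{\rm ac}(\R^2)}{4\pi}\Big)^{1/2}+C\big(\mu(\R^2)\,\mu_{\rm s}(\R^2)\big)^{1/4}.
\end{equation}

\emph{Step 3: proof of \eqref{eq:measure2}.}
Alberti's theorem \cite{Al} states that the singular part of the derivative of a vector-valued $BV$ function has a density of rank one with respect to its variation.
Hence, for any two elements of $\cV_\mu$, the fields $g$ are parallel $\mu_{\rm s}$-a.e.
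By separability, there is a Borel unit vector field $e$ such that, for each $u\in\cV_\mu$, the field $g$ is parallel to $e$ at $\mu_{\rm s}$-a.e.\ point.

Let $0<\eps<1$.
Choose finitely many disjoint compact sets $F_i$ of zero area, $i\ge1$, and unit vectors $e_i$, such that $|e-e_i|\le\eps$ on $F_i$ and $\mu_{\rm s}(\R^2\setminus F)\le\eps$, where $F=\bigcup_iF_i$.
Choose disjoint open sets $U_i\supset F_i$, with union $U$, such that $|U|+\mu(U\setminus F)\le\eps^2$.
Take smooth functions $\eta_0,\eta_1,\dots$ with $\sum_{i\ge0}\eta_i^2=1$, where for $i\ge1$ the function $\eta_i\in C_c^\infty(U_i)$ equals one near $F_i$.
Set
\[
 \mu_0=\one_{\R^2\setminus F}\,\mu+\one_U\,dx,\qquad\mu_i=\one_{U_i}(\mu+dx)\quad(i\ge1).
\]
Since $\nabla(\eta_iu)=\eta_ig\mu+u\nabla\eta_i\,dx$, convexity gives
\[
 B_{\mu_i}[\eta_iu]\le\int\eta_i^2|g|^2\,d\mu+\int u^2|\nabla\eta_i|^2\,dx,\qquad i\ge0 .
\]
Thus $\sum_iB_{\mu_i}[\eta_iu]\le B_\mu[u]+C_\eps\|u\|^2$, while $\sum_i\|\eta_iu\|^2=\|u\|^2$.
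It follows that
\begin{equation}\label{eq:IMS}
 N_\mu(\lam)\le N_{\mu_0}(\lam+C_\eps)+\sum_{i\ge1}N_i(\lam+C_\eps).
\end{equation}
Here $N_i$ is the counting function of $B_{\mu_i}$ restricted to those $v$ with $\nabla v=g'\mu_i$ and $g'$ parallel to $e$ on $F_i$.

Let $S_i$ be the symmetric matrix that acts as $\eps^{1/2}$ on $e_i$ and as $\eps^{-1/2}$ on $e_i^\perp$.
For $v$ as above, $|S_ig'|^2\le\omega|g'|^2$, where $\omega=2\eps$ on $F$ and $\omega=1/\eps$ elsewhere.
Let $\tilde\mu_i$ be the image of the measure $\omega\mu_i$ under $S_i^{-1}$.
Since $\det S_i=1$, we have $\|v\circ S_i\|=\|v\|$ and
\[
 B_{\tilde\mu_i}[v\circ S_i]=\int\omega^{-1}|S_ig'|^2\,d\mu_i\le B_{\mu_i}[v].
\]
Therefore \eqref{eq:measure1} yields
\[
 \sum_{i\ge1}N_i(\lam)\le\frac\lam2\sum_{i\ge1}\tilde\mu_i(\R^2)\le\frac\lam2\big(2\eps\mu(\R^2)+\eps\big).
\]
The singular part of $\mu_0$ has mass at most $\eps$, and its absolutely continuous part has mass at most $\mu_{\rm ac}(\R^2)+\eps^2$.
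We apply \eqref{eq:smallsing} to $\mu_0$, insert both bounds into \eqref{eq:IMS}, and let $\lam\to\infty$ and then $\eps\to0$.
\end{proof}

Finally, a Robin boundary may be viewed as a barrier.
For the Robin problem on arbitrary domains we refer to \cite{Da,AW}, and for asymptotics on domains with cusps to \cite{Ko}.

\begin{corollary}\label{cor:Robin}
Let $\Om\subset\R^2$ be a nonempty open set with $|\Om|<\infty$ and $\cH^1(\partial\Om)<\infty$, and let $\beta>0$.
Let $\lam_k$ be the min-max values, relative to $L^2(\Om)$, of the form
\[
 \int_\Om|\nabla u|^2\,dx+\beta\int_{\partial\Om}u^2\,d\cH^1,\qquad u\in H^1(\Om)\cap C_c(\overline\Om).
\]
Then
\[
 \lam_k\ge\frac{2k}{|\Om|+\beta^{-1}\cH^1(\partial\Om)}\quad\text{for all }k,\qquad\lim_{k\to\infty}\frac{\lam_k}k=\frac{4\pi}{|\Om|}.
\]
\end{corollary}

\begin{proof}
The extension of $u$ by zero is bounded and belongs to $W^{1,1}$ outside the closed set $\partial\Om$, which has finite length.
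By \cite[Proposition 4.4]{AFP}, it is a special function of bounded variation whose jump set lies in $\partial\Om$ up to a set of zero length.
At a jump point $x\in\partial\Om$, the one-sided limits belong to $\{0,u(x)\}$.
Hence the extension lies in $\cV_\mu$ for $\mu=\one_\Om dx+\beta^{-1}\cH^1|_{\partial\Om}$, and $B_\mu$ is bounded by the Robin form.
Theorem \ref{thm:measure} gives the upper bounds on the counting function, and Lemma \ref{lem:lower} gives the lower one.
\end{proof}

The assumption of finite length cannot be dropped.
If $\Om$ is a union of well separated discs of radii $1/j$, then the $j$-th disc has an eigenvalue at most $2\beta j$.
The lower limit of the counting function divided by $\lam$ is then at least $|\Om|/(4\pi)+1/(2\beta)$.

\section{Concluding remarks}\label{sec:conc}

We have determined when the critical eigenvalue bound \eqref{eq:critical} holds for media with merely integrable compliance.
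By Theorem \ref{thm:bound}, the algebraic condition that controls the lowest eigenvalue also controls all the others, with the order of growth predicted by Weyl's law.
By Theorem \ref{thm:Weyl}, the classical asymptotic coefficient is then correct as well, without any regularity of the medium or the domain.
In particular, in the critical dimension $d=2\ell$, the logarithmic correction that is needed for a rough density is not needed for a rough compliance, provided that $\A$ is canceling.

We have not determined the optimal constants.
For the gradient in the plane, the best constant $c$ in \eqref{eq:ON} satisfies $2\le c^2\le2\pi$.
The lower bound was obtained in the proof of Theorem \ref{thm:measure}, and the upper bound follows by testing with the Dirichlet eigenfunctions of a disc.
The value $c^2=2\pi$ would extend the planar Li--Yau inequality \cite{LY} to all scalar conductivities, and we do not know whether it is correct.

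\end{document}
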